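\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ac}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{HYPERBOLICITY OF THE AUBRY SET FOR RANDOMLY SWITCHED HAMILTON--JACOBI EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the random evolution behind a weakly coupled Hamilton--Jacobi system: finitely many Tonelli Hamiltonians on $\T^N$, switched by a Markov chain. Under a condition on Poisson brackets, the pathwise Aubry set is almost surely a single hyperbolic orbit, all solutions converge exponentially fast to one entire solution, and there is a smooth critical subsolution which is strict off that orbit. The condition is $C^\infty$--generic in every dimension as soon as there are two Hamiltonians. This proves the analogue of Ma\~n\'e's conjecture for random evolutions.
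\end{abstract}

\section{Introduction}

This paper determines the minimizing dynamics of the random evolution attached to a weakly coupled system of Hamilton--Jacobi equations. The data are Tonelli Hamiltonians $H_1,\dots,H_m$ on the torus $\T^N$, with $m\ge2$, and an irreducible coupling matrix $A$. The Markov chain $\omega$ generated by $-A$ selects the Hamiltonian in force at each time. This gives a random Hamiltonian flow and the equation
\begin{equation}\label{HJ}\tag{HJ$\omega$}
\partial_tu+H_{\omega(t)}(x,Du)=0\qquad\text{in }\R\times\T^N .
\end{equation}

Minimizing the expected action among curves which do not anticipate the chain leads to the weakly coupled system, see \cite{MSTY,DSZ}. Its Aubry set was introduced in \cite{DZ}. Ibrahim, Siconolfi and Zabad \cite{ISZ} study that set by means of random cycles, and they name three goals for the theory: a dynamical description of the Aubry set, the existence of regular subsolutions, and the analysis of the associated random evolutions. We pursue these goals for the random evolution itself. The action is then minimized path by path, and the minimizers are true orbits of the switched flow.

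For a single Hamiltonian, the model of a complete answer is Ma\~n\'e's conjecture \cite{Ma}: after adding a generic potential, the Aubry set should be one hyperbolic closed orbit. When this is so, the $C^1$ and $C^{1,1}$ critical subsolutions of \cite{FS,B1} can be improved to smooth ones \cite{B2}. Du, Su and Thieullen \cite{DST} have recently proved the conjecture in the $C^2$ topology.

We show that random switching between just two Hamiltonians produces this picture in every dimension and in the smooth topology. Our hypothesis, condition (S) of Definition \ref{defS}, asks that the differences $H_i-H_j$ and their iterated Poisson brackets with the $H_k$ separate points and tangent vectors. Under (S), for almost every path of the chain:
\begin{itemize}
\item there is exactly one global minimizer, and all its Lyapunov exponents are nonzero (Theorem \ref{main});
\item every solution of \eqref{HJ} converges exponentially fast, modulo constants, to a unique entire solution, which is smooth near the minimizer (Theorem \ref{main});
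\item there is a stationary critical subsolution which is $C^\infty$ in $x$ and strict exactly off the minimizer (Theorem \ref{smooth}).
\end{itemize}
Starting from arbitrary Hamiltonians, (S) is obtained by adding almost any two trigonometric polynomials of a fixed degree (Theorem \ref{generic}). It involves neither $A$ nor the cohomology class. Hence the conclusions hold in every class, and the effective Hamiltonian is $C^1$ (Corollary \ref{C1}). For comparison, a single Hamiltonian has a neutral direction along a periodic orbit, and the convergence rate can be only $1/t$ even if the orbit is hyperbolic \cite{CZ}.

The closest earlier results concern Burgers turbulence, where the Hamiltonian is $\frac12|p|^2$ plus a random potential $\sum_k\xi_k(t)F_k(x)$ with white noise or kicked coefficients. Uniqueness and hyperbolicity of the global minimizer were established on the circle by E, Khanin, Mazel and Sinai \cite{EKMS}, see also \cite{BK}. In higher dimension, uniqueness is due to Iturriaga and Khanin \cite{IK}. For kicked forcing, hyperbolicity is due to Khanin and Zhang \cite{KZ}, and exponential convergence to all three authors \cite{IKZ}. The higher dimensional results use coefficients with a density and assume that $(F_k)$ embeds the torus, so the number of forcing modes grows with $N$. Dirr and Souganidis \cite{DS} obtain convergence by another route, from the attractor of the unforced equation. In our setting the noise may take only two values, the Hamiltonians need not be mechanical, and nothing is assumed on their individual Aubry sets. To our knowledge this is the first hyperbolicity theorem for random minimizers under a bracket condition. Such conditions are familiar from the study of invariant densities of switched flows \cite{BH}.

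The only continuous randomness at our disposal lies in the switching times. The minimal action is a semiconcave function of them, and its derivatives are the energy jumps of the minimizer. We show that, for a suitable schedule of switchings, these jumps determine the orbit. This adapts the universal inputs of observability theory \cite{HK,Su}. The use of almost everywhere differentiability with respect to the noise comes from \cite{IK,KZ}. It does not by itself exclude several competing minimizers, and we rule these out by an ergodic argument in the spirit of \cite{AW}. Hyperbolicity follows from a quantitative form of the criterion of transverse Green bundles \cite{CI,KZ}.

Our theorems concern the pathwise problem. We do not claim regular subsolutions for the weakly coupled system itself. In fact, under (S), the critical value of the system is strictly smaller than the pathwise one (Theorem \ref{gap}).

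Section \ref{sec2} fixes the setting. Section \ref{sec3} deals with the switching times, and Section \ref{sec4} proves that \eqref{HJ} forgets its initial datum. Sections \ref{sec5} and \ref{sec6} contain the main results. Section \ref{sec7} treats genericity and the critical values. Two appendices collect standard material on minimizers and on invariant manifolds.

\section{Assumptions and preliminary results}\label{sec2}

We write $\X=\T^N\times\R^N$, and $d$ for the flat distance on $\T^N$ and on $\X$. For each $i\in\{1,\dots,m\}$ we assume:
\begin{itemize}
\item[(H1)] $H_i\in C^\infty(\X)$ and $D^2_pH_i$ is positive definite;
\item[(H2)] $H_i$ is superlinear in $p$;
\item[(H3)] the Lagrangian $L_i(x,q)=\max_p\{p\cdot q-H_i(x,p)\}$ satisfies $|D_xL_i|\le C(1+|L_i|)$.
\end{itemize}
Condition (H3) holds if $H_i$ is quadratic in $p$, or is the sum of a function of $p$ and a function of $x$. It is preserved by adding a potential and by translating $p$. We denote by $\phi^i_t$ the flow of $H_i$, and by $X_if=\frac d{dt}f\circ\phi^i_t|_{t=0}$ the Poisson bracket of $f$ with $H_i$. The matrix $A=(a_{ij})$ satisfies:
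\begin{itemize}
\item[(A1)] $a_{ij}\le0$ for $i\ne j$;
\item[(A2)] its rows sum to zero;
\item[(A3)] it is irreducible.
\end{itemize}
Let $\PP$ be the law of the stationary chain with generator $-A$, on c\`adl\`ag paths $\omega:\R\to\{1,\dots,m\}$. The shifts are denoted by $\theta_t$, and $\theta=\theta_1$ is ergodic.

Fix $\omega$. An \emph{orbit} is a continuous curve $z=(\gamma,p)$ in $\X$ which follows $\phi^i$ while $\omega=i$. We set
\[
\Ac_{s,t}(\gamma)=\int_s^tL_{\omega(r)}(\gamma,\dot\gamma)\,dr,\qquad
h_{s,t}(x,y)=\inf\{\Ac_{s,t}(\gamma)\mid\gamma(s)=x,\ \gamma(t)=y\},
\]
\[
T_{s,t}\varphi(y)=\min_x\{\varphi(x)+h_{s,t}(x,y)\},\qquad
\check T_{s,t}\psi(x)=\max_y\{\psi(y)-h_{s,t}(x,y)\}.
\]
A \emph{minimizer} is a curve realizing $h_{s,t}$. A \emph{global minimizer} is a curve on $\R$ which is a minimizer on every compact interval. The following facts are proved in Appendix \ref{appA}.

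\begin{proposition}\label{basic}
There are a constant $C$ and a set $K=\T^N\times\overline B_R$, depending only on the Hamiltonians, with the following properties.
\begin{itemize}
\item[(a)] Minimizers exist, and each is the projection of an orbit, with $p=D_qL_\omega(\gamma,\dot\gamma)$. If $t-s\ge1$, this orbit lies in $K$.
\item[(b)] If $t-s\ge1$ and $(\gamma,p)$ is a minimizer from $x$ to $y$, then
\[
h_{s,t}(x+\xi,y+\eta)\le h_{s,t}(x,y)-p(s)\cdot\xi+p(t)\cdot\eta+C(|\xi|^2+|\eta|^2).
\]
Moreover $h_{s,t}$ is $C$--Lipschitz in each variable.
\item[(c)] Curves of bounded action on a fixed interval are equicontinuous, and the action is lower semicontinuous under uniform convergence.
\item[(d)] If $\varphi$ is Lipschitz, then $(t,x)\mapsto T_{s,t}\varphi(x)$ solves \eqref{HJ} a.e.\ for $t>s$. It is Lipschitz, with a constant depending only on that of $\varphi$.
\end{itemize}
\end{proposition}

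We identify minimizers with their orbits. By compactness, global minimizers exist for every $\omega$. The subadditive ergodic theorem defines the \emph{pathwise critical value} $\beta_*$ through
\[
\lim_{t\to+\infty}\frac1t\,h_{0,t}(x,y)=-\beta_*\qquad\text{a.s.\ and in mean, uniformly in }x,y .
\]

\begin{definition}
A function $u$ on $\R\times\T^N$ is an \emph{entire solution} if $u(t,\cdot)=T_{s,t}u(s,\cdot)$ for all $s<t$. A function $v$ is a \emph{conjugate solution} if $v(s,\cdot)=\check T_{s,t}v(t,\cdot)$ for all $s<t$.
\end{definition}

Both kinds of functions are uniformly Lipschitz, are a.e.\ subsolutions of \eqref{HJ}, and satisfy
\begin{equation}\label{dom}
u(t,\gamma(t))-u(s,\gamma(s))\le\Ac_{s,t}(\gamma)\qquad\text{for every curve }\gamma .
\end{equation}
A curve giving equality is \emph{calibrated}. Every point is the end of a curve calibrated by $u$ on a negative half--line, and the origin of a curve calibrated by $v$ on a positive half--line.

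The memory of the evolution is measured by
\[
\Delta_{s,t}=\max_{x,x',y,y'}\{h_{s,t}(x,y)+h_{s,t}(x',y')-h_{s,t}(x,y')-h_{s,t}(x',y)\}.
\]
Write $\osc=\max-\min$. Inserting optimal points in the definitions, we get
\begin{equation}\label{osc}
\osc(T_{s,t}\varphi-T_{s,t}\varphi')\le\Delta_{s,t},\qquad
\osc(\check T_{s,t}\psi-\check T_{s,t}\psi')\le\Delta_{s,t}.
\end{equation}
This also applies to data which are infinite off one point, so to $h_{s,t}(x,\cdot)$ and $-h_{s,t}(\cdot,y)$. In particular $\Delta_{s,t}$ does not increase when $[s,t]$ is enlarged.

\begin{definition}\label{defS}
The \emph{observables} are the functions
\[
X_{j_1}\cdots X_{j_k}(H_i-H_j),\qquad k\ge0,\quad i,j,j_1,\dots,j_k\in\{1,\dots,m\}.
\]
Condition (S) holds on a subset of $\X$ if the observables separate its points, and their differentials span the cotangent space of $\X$ at each of its points.
\end{definition}

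In Sections \ref{sec3}--\ref{sec6} we assume (H1)--(H3), (A1)--(A3), and (S) on $K$.

\begin{rem}
Let $H_i=H+V_i$, and suppose that $(V_i-V_1)_i$ embeds $\T^N$. This is the counterpart of the hypothesis of \cite{IK,KZ}. Then (S) holds with $k\le1$, since the corresponding observables determine $x$ and $D_pH(x,p)$. Some separation is necessary: if all the $H_i$ are invariant under a nontrivial translation of $\T^N$, the global minimizer is never unique.
\end{rem}

\section{Properties of switching times}\label{sec3}

A \emph{schedule} is a sequence of states $i_0,\dots,i_n$ with $a_{i_{l-1}i_l}<0$ for all $l$. Given $0\le\tau_1\le\dots\le\tau_n<1$, consider the path on $[0,1]$ which switches from $i_{l-1}$ to $i_l$ at time $\tau_l$. Let $z(\cdot)$ be its orbit with $z(0)=z$. We record the energy jumps
\[
O(z,\tau)=\big((H_{i_l}-H_{i_{l-1}})(z(\tau_l))\big)_{1\le l\le n}\in\R^n .
\]

\begin{proposition}\label{schedule}
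There are a schedule, a closed ball $\mathcal B\subset\{0<\tau_1<\dots<\tau_n<1\}$ with nonempty interior, and $c>0$ such that
\begin{equation}\label{embed}
|O(z,\tau)-O(z',\tau)|\ge c\,d(z,z')\qquad\text{for all }z,z'\in K,\ \tau\in\mathcal B .
\end{equation}
\end{proposition}

\begin{proof}
By (S) and compactness, there is $k$ such that the observables with at most $k$ brackets form a map which is injective and immersive on $K$. This property is stable under perturbations which are $C^1$--small near $K$, and it gives a lower Lipschitz bound which is locally uniform in the map.

Let $\mathcal T$ be the finite dimensional algebra of noncommutative polynomials in $e_1,\dots,e_m$, modulo terms of degree larger than $k$. Let $\Sigma$ be the semigroup generated by the $\exp(te_j)$, $t\ge0$. Differentiating at $t=0$, we see that $\Sigma$ spans $\mathcal T$. Since the elements of $\Sigma$ are invertible, $g\Sigma$ spans $\mathcal T$ for every $g\in\Sigma$. We can therefore choose inductively a basis $g_1,\dots,g_D$ of $\mathcal T$ with $g_1\in\Sigma$ and $g_{l+1}\in g_l\Sigma$. Thus each $g_l$ is an initial part of one product $\exp(t_1e_{j_1})\exp(t_2e_{j_2})\cdots$.

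If $g_l$ consists of the first $q$ factors, put $\Phi_{l,\eps}=\phi^{j_q}_{\eps t_q}\circ\dots\circ\phi^{j_1}_{\eps t_1}$. For a smooth $f$, Taylor's formula gives, locally in $C^1$,
\[
f\circ\Phi_{l,\eps}=\sum_{|\alpha|\le k}\eps^{|\alpha|}(g_l)_\alpha X_\alpha f+O(\eps^{k+1}).
\]
Here $\alpha$ runs over words, $(g_l)_\alpha$ are the coefficients of $g_l$, and $X_\alpha$ is the corresponding product of the $X_j$. The matrix $((g_l)_\alpha)$ is invertible. So there are constants $c_{\alpha l}$ with
\[
\eps^{-|\alpha|}\sum_lc_{\alpha l}\,f\circ\Phi_{l,\eps}\to X_\alpha f\qquad\text{locally in $C^1$, as }\eps\to0 .
\]
Consequently, for a small fixed $\eps$, the map
\begin{equation}\label{obs}
z\mapsto\big((H_i-H_j)(\Phi_{l,\eps}z)\big)_{i,j,l}
\end{equation}
is injective and immersive on $K$, because a linear image of it is.

The points $\Phi_{l,\eps}z$ lie successively on the orbit of one path, and we may assume that its duration is less than $1$. By (A3), we can insert visits of zero duration so that all transitions are allowed and all states are visited at each of the $D$ observation instants. This yields a schedule and times $\tau^0$ for which \eqref{obs} is a linear function of $O(z,\tau^0)$. Hence \eqref{embed} holds for $\tau$ near $\tau^0$, and we take $\mathcal B$ inside this neighborhood and the open simplex.
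\end{proof}

We fix this schedule. Let $\mathcal W$ be the event that $\omega$ follows it on $[0,1]$ with $\tau\in\mathcal B$. Then $\PP(\mathcal W)>0$. Conditionally on $\mathcal W$, the vector $\tau$ has a positive density on $\mathcal B$, and by the Markov property $\omega|_{(-\infty,0]}$, $\tau$ and $\omega|_{[1,\infty)}$ are independent. On $\mathcal W$ we write $h^\tau$ for $h_{0,1}$.

\begin{proposition}\label{times}
Let $\varphi,\psi:\T^N\to\R\cup\{+\infty\}$ be lower semicontinuous and not identically $+\infty$. For $\tau\in\mathcal B$ set
\[
S(\tau)=\min_{x,y}\{\varphi(x)+h^\tau(x,y)+\psi(y)\}.
\]
\begin{itemize}
\item[(a)] $S$ is semiconcave. If it is differentiable at an interior point $\tau$, then $DS(\tau)=O(z(0),\tau)$ for every orbit $z$ realizing $S(\tau)$.
\item[(b)] For a.e.\ $\tau$ there are $\kappa>0$ and $\bar z\in K$ such that every minimizer $z=(\gamma,p)$ on $[0,1]$ satisfies
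\[
\varphi(\gamma(0))+\Ac_{0,1}(\gamma)+\psi(\gamma(1))-S(\tau)\ge\kappa\,d(z(0),\bar z)^2 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $z$ be a minimizer for the times $\tau$, from $x$ to $y$. Reparametrize it affinely on each holding interval, so that the switching times become $\tau+\delta\in\mathcal B$. If a duration changes from $\ell$ to $\ell'$, the action of that piece becomes
\[
\int\frac{\ell'}{\ell}\,L_i\Big(\gamma,\frac{\ell}{\ell'}\dot\gamma\Big)\,dt=\int L_i(\gamma,\dot\gamma)\,dt-(\ell'-\ell)H_i(z)+O(|\ell'-\ell|^2).
\]
The remainder is uniform, because $z$ lies in $K$ and the durations are bounded below on $\mathcal B$. Summing over the pieces, we get
\begin{equation}\label{semi}
h^{\tau+\delta}(x,y)\le h^\tau(x,y)+O(z(0),\tau)\cdot\delta+C_0|\delta|^2 .
\end{equation}
This proves (a).

By Alexandrov's theorem, for a.e.\ $\tau$ there is $C_1$ with
\[
S(\tau+\delta)\ge S(\tau)+DS(\tau)\cdot\delta-C_1|\delta|^2\qquad\text{for small }\delta .
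\]
Let $\bar z$ be the initial point of an orbit realizing $S(\tau)$. Let $e$ be the left--hand side in (b), and put $b=O(\bar z,\tau)-O(z(0),\tau)$. By (a) and \eqref{semi},
\[
b\cdot\delta\le e+(C_0+C_1)|\delta|^2\qquad\text{for small }\delta .
\]
Since $O$ is bounded on $K$, we may take $\delta=\mu b$ with a small $\mu>0$ independent of $z$. Then $e\ge\mu|b|^2/2$, and \eqref{embed} gives (b).
\end{proof}

\section{Loss of memory}\label{sec4}

\begin{theorem}\label{memory}
Almost surely, for every $r\in\R$, we have $\Delta_{r,t}\to0$ as $t\to+\infty$ and $\Delta_{s,r}\to0$ as $s\to-\infty$.
\end{theorem}

We first need a stationary subsolution which depends only on the future of the chain.

\begin{lemma}\label{future}
There are bounded functions $a(x,\omega)$ and $c(\omega)$, measurable with respect to $\omega|_{[0,\infty)}$, such that $a$ is $C$--Lipschitz in $x$, $\EE c=-\beta_*$, and a.s.
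\begin{equation}\label{ac}
a(y,\theta\omega)-a(x,\omega)+c(\omega)\le h_{0,1}(x,y)\qquad\text{for all }x,y .
\end{equation}
\end{lemma}

\begin{proof}
Put $a_n(x,\omega)=h_{0,n}(0,0)-h_{0,n}(x,0)$ for $n\ge1$, and $c_n(\omega)=h_{0,n}(0,0)-h_{1,n}(0,0)$ for $n\ge2$. These functions are uniformly bounded and depend only on the future, and $a_n$ is $C$--Lipschitz. Moreover
\[
a_{n-1}(y,\theta\omega)-a_n(x,\omega)+c_n(\omega)=h_{0,n}(x,0)-h_{1,n}(y,0)\le h_{0,1}(x,y).
\]
So the Ces\`aro means of $(a_n,c_n)$ satisfy \eqref{ac} up to an error $O(1/n)$. Since $\EE c_n=\EE h_{0,n}(0,0)-\EE h_{0,n-1}(0,0)$, the Ces\`aro means of $\EE c_n$ tend to $-\beta_*$. Take a weak $L^2$ limit point of the means. All the required properties are convex and closed, so they hold in the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{memory}]
Let $\mathcal L$ be the compact set of $C$--Lipschitz functions on $\T^N$ vanishing at $0$. Given $u_0,u_0'\in\mathcal L$, put $u_n=T_{0,n}u_0$ and $u'_n=T_{0,n}u'_0$. Then
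\[
Y_n=\big(\omega(n),\ u_n-u_n(0),\ u_n'-u_n'(0)\big)
\]
is a Feller Markov chain on a compact space.

Let $Y_0$ be distributed according to an ergodic stationary measure $\nu$ of this chain, and let $\omega|_{[0,\infty)}$ be conditionally independent of $Y_0$ given $\omega(0)$. We claim that $u_0=u_0'$ almost surely.

The shift on the pairs $(Y_0,\omega|_{[0,\infty)})$ preserves their law and is ergodic. Indeed, if $I$ is bounded and invariant, then $g(Y_0)=\EE[I\mid Y_0]$ is harmonic, hence $\nu$--a.e.\ constant, and $I=\lim g(Y_n)$ by martingale convergence.

The sequence $\max(u_n-u_n')$ is nonincreasing and $\min(u_n-u_n')$ is nondecreasing. Their difference is stationary, so both are a.s.\ constant in $n$. Let $Z_n^+$ and $Z_n^-$ be the sets where the maximum and the minimum are attained. Then
\begin{equation}\label{back}
\text{for each }y\in Z^\pm_{n+1}\text{ there is }x\in Z_n^\pm\text{ with }u_{n+1}(y)=u_n(x)+h_{n,n+1}(x,y).
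\end{equation}
For $Z^-$, take $x$ optimal for $u_{n+1}(y)$. Then $(u_n-u_n')(x)\le(u_{n+1}-u'_{n+1})(y)$, so $x\in Z_n^-$. For $Z^+$, take $x$ optimal for $u'_{n+1}(y)$. The opposite inequality holds and must be an equality, so $x\in Z_n^+$ and $x$ is also optimal for $u_{n+1}(y)$.

Using Lemma \ref{future}, define
\[
v_n(x)=a(x,\theta^n\omega)+\sum_{k=0}^{n-1}c(\theta^k\omega),\qquad M_n^\pm=\min_{Z_n^\pm}(u_n-v_n).
\]
By \eqref{ac} and \eqref{back},
\begin{equation}\label{sandwich}
M_n^\pm\le\min_{x\in Z_n^\pm,\ y\in\T^N}\{u_n(x)+h_{n,n+1}(x,y)-v_{n+1}(y)\}\le M_{n+1}^\pm .
\end{equation}
The increments of $M_n^\pm$ are thus nonnegative, and they are stationary. Their mean is zero, because
\[
M^\pm_n=h_{0,n}(0,0)-\sum_{k=0}^{n-1}c(\theta^k\omega)+O(1).
\]
Hence both inequalities in \eqref{sandwich} are equalities. It follows that $M_0^+-M_0^-$ is shift invariant, and therefore a.s.\ equal to a deterministic constant $I$.

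Now condition on $\mathcal W$, and set
\[
S^\pm(\tau)=\min_{x\in Z_0^\pm,\ y\in\T^N}\{u_0(x)+h^\tau(x,y)-a(y,\theta\omega)\}.
\]
The data $u_0$, $Z_0^\pm$ and $a(\cdot,\theta\omega)$ are jointly independent of $\tau$. By Fubini's theorem, for almost all data we have $S^+(\tau)-S^-(\tau)=I$ for a.e.\ $\tau\in\mathcal B$, and then for all $\tau$ by continuity. At a common point of differentiability the two gradients agree. By Proposition \ref{times}(a) and \eqref{embed}, the orbits realizing $S^+$ and $S^-$ have the same initial point. Thus $Z_0^+\cap Z_0^-\ne\emptyset$, that is, $\osc(u_0-u_0')=0$. This event is invariant and has positive probability, so the claim follows.

By ergodic decomposition, $u_0=u_0'$ a.s.\ for every stationary measure. Let now $u_0,u_0'\in\mathcal L$ be deterministic. The Ces\`aro means of the laws of $Y_n$ accumulate only at stationary measures, and $\osc(u_n-u_n')$ is nonincreasing. So $\osc(u_n-u_n')\to0$ a.s. The convergence is a.s.\ uniform in $u_0,u_0'$, since $\mathcal L$ is compact and $T_{0,n}$ is nonexpansive.

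We apply this, from time $1$ on, to the functions $h_{0,1}(x,\cdot)$ and obtain $\Delta_{0,n}\to0$ a.s. Then $\Delta_{-n,0}\to0$ in probability by stationarity, and a.s.\ by monotonicity. Integer shifts and monotonicity give the assertion for every $r$.
\end{proof}

\section{Dynamical description of the Aubry set}\label{sec5}

Here is our first main result.

\begin{theorem}\label{main}
There is a deterministic $\lambda>0$ such that the following hold almost surely.
\begin{itemize}
\item[(i)] There is exactly one global minimizer $z_*=(\gamma_*,p_*)$.
\item[(ii)] The linearized flow along $z_*$ has $N$ positive and $N$ negative Lyapunov exponents. Its stable and unstable spaces are transverse to the vertical $\{0\}\times\R^N$.
\item[(iii)] Up to constants there is exactly one entire solution $u$ and one conjugate solution $v$. For some $C(\omega)<\infty$, all $t\ge1$ and all $\varphi\in C(\T^N)$,
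\[
\osc\big(T_{0,t}\varphi-u(t,\cdot)\big)+\osc\big(T_{-t,0}\varphi-u(0,\cdot)\big)\le C(\omega)e^{-\lambda t}.
\]
\item[(iv)] For every $t$, the functions $u(t,\cdot)$ and $v(t,\cdot)$ are $C^\infty$ near $\gamma_*(t)$. There the graphs of their gradients are the local unstable and stable manifolds of $z_*(t)$, respectively.
\end{itemize}
\end{theorem}

We start by constructing $u$ and $v$. Let $\omega$ be as in Theorem \ref{memory}, and let $z_*=(\gamma_*,p_*)$ be any global minimizer. Define
\begin{align*}
u(t,x)&=\lim_{s\to-\infty}\big[h_{s,t}(\gamma_*(s),x)-\Ac_{s,0}(\gamma_*)\big],\\
v(t,x)&=\lim_{s\to+\infty}\big[\Ac_{0,s}(\gamma_*)-h_{t,s}(x,\gamma_*(s))\big].
\end{align*}
At $x=\gamma_*(t)$ both brackets equal $\Ac_{0,t}(\gamma_*)$. By \eqref{osc} and Theorem \ref{memory}, the limits therefore exist uniformly in $x$. They are an entire and a conjugate solution, and they are the only ones up to constants. Moreover $u(t,\cdot)-u(t,0)$ depends only on $\omega|_{(-\infty,t]}$, and $v(t,\cdot)-v(t,0)$ depends only on $\omega|_{[t,\infty)}$.

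Since $\gamma_*$ is minimizing, $v\le u$, with equality along $\gamma_*$. Another global minimizer would thus give the same $u$ and $v$ up to a common constant. Define the \emph{excess} of a curve by
\[
E_{s,t}(\gamma)=u(s,\gamma(s))+\Ac_{s,t}(\gamma)-v(t,\gamma(t)).
\]
By \eqref{dom}, it is nonnegative and does not decrease when $[s,t]$ is enlarged. A curve on $\R$ is a global minimizer if and only if all its excesses vanish.

\begin{proof}[Proof of Theorem \ref{main}(i)]
On $\mathcal W$ we apply Proposition \ref{times}(b) to $\varphi=u(0,\cdot)-u(0,0)$ and $\psi=v(1,0)-v(1,\cdot)$, which are independent of $\tau$. Almost surely on $\mathcal W$ there are $\kappa>0$ and $\bar z$ with
\begin{equation}\label{nondeg}
E_{0,1}(\gamma)\ge\kappa\,d(z(0),\bar z)^2\qquad\text{for all minimizers $z=(\gamma,p)$ on }[0,1].
\end{equation}
So every global minimizer passes through $\bar z$ at time $0$. Uniqueness is an invariant event of positive probability, hence it holds a.s.
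\end{proof}

For a curve $\gamma$ and an orbit $z$ we write
\[
d_t=d(\gamma(t),\gamma_*(t)),\qquad D_t=d(z(t),z_*(t)).
\]
If $z$ stays in $K$, then $D_t\le e^{C|t-s|}D_s$. Passing to the limit in Proposition \ref{basic}(b), we find
\begin{equation}\label{quad}
\begin{aligned}
u(t,\gamma_*(t)+\xi)&\le u(t,\gamma_*(t))+p_*(t)\cdot\xi+C|\xi|^2,\\
v(t,\gamma_*(t)+\xi)&\ge v(t,\gamma_*(t))+p_*(t)\cdot\xi-C|\xi|^2 .
\end{aligned}
\end{equation}
We combine these with Proposition \ref{basic}(b) for $\gamma_*$. The linear terms cancel, and we get
\begin{equation}\label{upper}
E_{s,t}(\gamma)\le C(d_s^2+d_t^2)\qquad\text{for every minimizer on }[s,t],\quad t-s\ge1 .
\end{equation}

A \emph{Jacobi field} is a solution $\zeta=(J,\Pi)$ of the Hamiltonian equations linearized along $z_*$. Let
\[
Q(\xi)=\int_\R D^2L_{\omega(t)}(\gamma_*,\dot\gamma_*)\big[(\xi,\dot\xi),(\xi,\dot\xi)\big]\,dt
\]
be the second variation. Its coefficients are bounded, and $Q\ge0$ on $H^1(\R;\R^N)$. For $\xi=J$ the integrand equals $\frac d{dt}(\Pi\cdot J)$. Consequently, for a compactly supported Lipschitz function $\chi$,
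\begin{equation}\label{cutoff}
Q(\chi J)=\int_\R\dot\chi^2\,D_q^2L_{\omega(t)}(\gamma_*,\dot\gamma_*)[J,J]\,dt,
\end{equation}
since the remaining terms add up to $\frac d{dt}(\chi^2\,\Pi\cdot J)$.

\begin{lemma}\label{conj}
Let $\zeta=(J,\Pi)$ be a Jacobi field. Assume that $J$ vanishes at both ends of an interval, or at the end of a half--line on which $\zeta$ decays exponentially. Then $\zeta=0$.
\end{lemma}

\begin{proof}
Extend $J$ by zero outside that interval or half--line. The result $\xi$ belongs to $H^1$ and has $Q(\xi)=0$. It minimizes $Q$, so it solves the linearized equation on $\R$. As it vanishes on a half--line, it vanishes identically.
\end{proof}

We can now fix a deterministic $\kappa\in(0,1)$ and an event $G$ with $\PP(G)>0$ on which
\begin{itemize}
\item[(G1)] $E_{0,1}(\gamma)\ge\kappa D_0^2$ for every minimizer on $[0,1]$;
\item[(G2)] $E_{0,1}(\gamma)\ge\kappa(d_0^2+d_1^2)$ for every curve on $[0,1]$;
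\item[(G3)] $|J(0)|^2+|J(1)|^2\ge\kappa|\zeta(0)|^2$ for every Jacobi field.
\end{itemize}
Indeed, with a random constant, (G1) is \eqref{nondeg}. Property (G2) follows by replacing a curve with a minimizer having the same ends, and (G3) follows from Lemma \ref{conj}.

We call an integer $r$ a \emph{good time} if $\theta^r\omega\in G$. Almost surely the good times form an increasing sequence $(r_j)_{j\in\mathbb Z}$ with $r_j/j\to1/\PP(G)$ as $|j|\to\infty$. On $G$ we index it so that $r_0=0$.

\begin{lemma}\label{linear}
There is a deterministic $C_2$ such that, a.s.\ on $G$, every Jacobi field satisfies
\[
|\zeta(0)|^2\le\frac{C_2}{n}\max_{|j|\le n}|\zeta(r_j)|^2\qquad\text{for all }n\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\chi$ vanish before $r_{-n}$. Let it increase linearly by $1/n$ on each $[r_j,r_j+1]$ with $-n\le j\le-1$, decrease in the same way on those with $1\le j\le n$, and be locally constant elsewhere. Then $\chi$ has compact support and equals $1$ on $[0,1]$. Since $|J|\le C|\zeta(r_j)|$ on $[r_j,r_j+1]$, formula \eqref{cutoff} gives
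\[
Q(\chi J)\le\frac Cn\max_{|j|\le n}|\zeta(r_j)|^2 .
\]
On the other hand, let $\gamma_\eps=\gamma_*+\eps\chi J$, and let $[s,t]$ contain the support of $\chi$. By (G2) and (G3), for small $\eps$,
\[
\frac{\eps^2}2Q(\chi J)+o(\eps^2)=E_{s,t}(\gamma_\eps)\ge E_{0,1}(\gamma_\eps)\ge\kappa^2\eps^2|\zeta(0)|^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{nonlinear}
There are an integer $R_0$ and an event $G'\subset G$ with $\PP(G')>0$ on which every minimizer on an interval $[s,t]\supset[-R_0,R_0]$ satisfies
\[
D_0^2\le\tfrac15(d_s^2+d_t^2).
\]
\end{lemma}

\begin{proof}
Fix $n$ with $2CC_2/(\kappa n)\le1/5$, where $C$ is the constant in \eqref{upper}. Let $\omega\in G$. The finitely many maps $z(0)\mapsto z(r_j)$, $|j|\le n$, are differentiable. So Lemma \ref{linear} yields $\delta(\omega)>0$ such that
\[
D_0^2\le\frac{2C_2}n\max_{|j|\le n}D_{r_j}^2\qquad\text{for every orbit with }D_0\le\delta(\omega).
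\]
By (i) and compactness, there is $R(\omega)>\max_{|j|\le n}|r_j|+1$ such that every minimizer on $[-R(\omega),R(\omega)]$ has $D_0\le\delta(\omega)$. For a minimizer on a larger interval $[s,t]$, property (G1) at time $r_j$ and \eqref{upper} give
\[
\kappa D_{r_j}^2\le E_{r_j,r_j+1}(\gamma)\le E_{s,t}(\gamma)\le C(d_s^2+d_t^2),\qquad|j|\le n .
\]
It remains to take $G'=G\cap\{R\le R_0\}$ with $R_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)--(iv)]
(ii) Take $n\ge4C_2$ and a nonzero Jacobi field $\zeta$. By Lemma \ref{linear}, for each $j$ there is $j'$ with $|j'-j|\le n$ and $|\zeta(r_{j'})|\ge2|\zeta(r_j)|$. Iterating, we find $j_k$ with
\[
|j_k|\le nk,\qquad|\zeta(r_{j_k})|\ge2^k|\zeta(r_0)|.
\]
Since $r_j=O(|j|)$, the field grows exponentially along a sequence of times tending to $+\infty$ or $-\infty$. By Oseledets' theorem (Appendix \ref{appB}), zero is not an exponent. The flow is symplectic, so there are $N$ exponents of each sign. Transversality to the vertical, at every time, is given by Lemma \ref{conj}.

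(iii) Let $(\rho_j)_{j\in\mathbb Z}$ consist of every $R_0$--th integer $r$ with $\theta^r\omega\in G'$. Then $\rho_{j+1}-\rho_j\ge R_0$, and $\rho_j/j\to\ell:=R_0/\PP(G')$. For a minimizer on $[\rho_a,\rho_b]$, Lemma \ref{nonlinear} gives
\begin{equation}\label{three}
d_{\rho_j}^2\le D^2_{\rho_j}\le\tfrac15\big(d^2_{\rho_{j-1}}+d^2_{\rho_{j+1}}\big),\qquad a<j<b .
\end{equation}
As $\frac15(4+\frac14)<1$, the discrete maximum principle yields
\begin{equation}\label{turnpike}
d_{\rho_j}^2\le4^{-(j-a)}d_{\rho_a}^2+4^{-(b-j)}d_{\rho_b}^2,\qquad a\le j\le b .
\end{equation}

Let $\rho_a,\rho_b$ be the first and last of these times in $[0,t]$, so that $(b-a)/t\to1/\ell$. Let $r=\rho_j$ with $j=\lfloor(a+b)/2\rfloor$. Take minimizers on $[0,t]$ from $x$ to $y'$ and from $x'$ to $y$. At time $r$ they are within $C2^{-(b-a)/2}$ of each other. We exchange their second halves and use the Lipschitz bounds for $h_{0,r}$ and $h_{r,t}$. This gives
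\[
\Delta_{0,t}\le C2^{-(b-a)/2}.
\]
The same argument applies to $\Delta_{-t,0}$. In view of \eqref{osc}, assertion (iii) holds for any $\lambda<(\log2)/(2\ell)$.

(iv) Fix $t$, and let $z=(\gamma,p)$ be calibrated by $u$ on $(-\infty,t]$, with $\gamma(t)=x$. By \eqref{quad},
\[
E_{s,t}(\gamma)=u(t,x)-v(t,x)\le Cd_t^2\qquad\text{for all }s<t .
\]
Fix $\rho_b\le t-1$. By (G1), $\kappa D_{\rho_b}^2\le Cd_t^2$. Let $a\to-\infty$ in \eqref{turnpike}, and use \eqref{three} and $\rho_{j+1}-\rho_j=o(|j|)$. For small $\mu>0$ we obtain
\[
D_s\le C(\omega,t)\,e^{-\mu(t-s)}\,d(x,\gamma_*(t))\qquad\text{for all }s\le t .
\]
So, if $x$ is close to $\gamma_*(t)$, the point $z(t)$ is close to $z_*(t)$ and belongs to its local unstable manifold (Appendix \ref{appB}). By (ii), this manifold is, near $z_*(t)$, the graph of a smooth map $g$. Wherever $u(t,\cdot)$ is differentiable, $Du(t,x)=p(t)$. Hence $Du(t,\cdot)=g$ a.e.\ near $\gamma_*(t)$, and $u(t,\cdot)$ is smooth there. The proof for $v$ is the same, with time reversed.
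\end{proof}

\section{Smooth critical subsolutions}\label{sec6}

We now show that the graph of $\gamma_*$ is the Aubry set in the PDE sense: it is the obstruction to strictness of critical subsolutions.

\begin{definition}
A \emph{critical subsolution} is a measurable family of Lipschitz functions $w(\cdot,\cdot,\omega)$ on $\R\times\T^N$, defined on a shift invariant set of full probability, such that:
\begin{itemize}
\item $\partial_tw+H_{\omega(t)}(x,Dw)\le0$ a.e.;
\item it is stationary, that is, $w(t+s,x,\omega)-w(t,x,\theta_s\omega)$ does not depend on $(t,x)$;
\item $w(t,0,\omega)/t\to-\beta_*$ as $t\to+\infty$.
\end{itemize}
It is \emph{strict} at a point if the first inequality holds near that point with a negative constant in place of $0$.
\end{definition}

\begin{theorem}\label{smooth}
Any critical subsolution is, almost surely, strict at no point $(t,\gamma_*(t))$. There is a critical subsolution which is $C^\infty$ in $x$ for every $t$, and strict at all other points.
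\end{theorem}

\begin{proof}
Let $w$ be a critical subsolution. The quantities
\[
\Ac_{n,n+1}(\gamma_*)-w(n+1,\gamma_*(n+1))+w(n,\gamma_*(n))
\]
are nonnegative and stationary, and their averages tend to $0$. So they vanish a.s. Strictness at a point of the graph of $\gamma_*$ would make one of them positive. This proves the first assertion. For the second we write $\mathcal Hf=\partial_tf+H_{\omega(t)}(x,Df)$, and proceed in two steps.

\emph{Step 1: a Lipschitz strict subsolution.} We use the averaging device of weak KAM theory \cite{Fa}. Set
\[
v^s(t,\cdot)=T_{s,t}v(s,\cdot),\qquad w(t,x)=\int_{-\infty}^te^{s-t}v^s(t,x)\,ds,\qquad\sigma=w-v .
\]
We have $v\le v^s\le u$, so $\sigma$ is nonnegative and bounded. By Proposition \ref{basic}(d), the functions $w$ and $\sigma$ are uniformly Lipschitz. By convexity,
\[
\mathcal Hw\le-\sigma\qquad\text{a.e.}
\]
Since $v^s=u$ along $\gamma_*$, Theorem \ref{memory} shows that $v^s(t,\cdot)\to u(t,\cdot)$ as $s\to-\infty$. Thus $\sigma$ vanishes exactly where $u=v$. At such a point, a backward curve calibrated by $u$ and a forward curve calibrated by $v$ join into a curve of zero excess, which is $\gamma_*$. So $\{\sigma=0\}$ is the graph of $\gamma_*$.

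\emph{Step 2: regularization.} Let $\varrho_r$ be a standard mollifier in $x$ of radius $r$. For $k\in\mathbb Z$ put $\sigma_k=\sigma*\varrho_{\eps_02^{-k}}$, with $\eps_0$ so small that $|\sigma_k-\sigma|\le2^{-k}/8$. Take $\chi\in C_c^\infty((1/4,4);[0,1])$ equal to $1$ on $[1/2,2]$, and put
\[
\hat\sigma=\sum_k2^{-k}\chi(2^k\sigma_k).
\]
Only the indices with $1/8<2^k\sigma<5$ contribute. Hence $\hat\sigma$ is uniformly Lipschitz, $\frac23\sigma\le\hat\sigma\le16\sigma$, and $|D^j\hat\sigma|\le C_j\sigma^{1-j}$ where $\sigma>0$.

For a Lipschitz function $r(t,x)\ge0$, write
\[
f_r(t,x)=\int f(t,x+r(t,x)y)\,\varrho_1(y)\,dy .
\]
Suppose that $f$ and $g$ are Lipschitz and $\mathcal Hf\le g$. Then $|f_r-f|\le Cr$, and Jensen's inequality gives
\[
\mathcal Hf_r\le g+C(r+|Dr|+|\partial_tr|)\qquad\text{a.e.\ on }\{r>0\}.
\]
Let $\tilde w=w_{r_1}$ with $r_1=\eps\hat\sigma^2$, and $\tilde v=v_{r_2}$ with $r_2=\eps e^{-48/\hat\sigma}$. Note that
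\[
r_2+|Dr_2|+|\partial_tr_2|\le C\eps\sigma^{-2}e^{-3/\sigma}.
\]
For a small deterministic $\eps$ we therefore have
\[
\mathcal H\tilde w\le-\frac\sigma2,\qquad\mathcal H\tilde v\le\frac\sigma4e^{-2/\sigma},\qquad\frac\sigma2\le\tilde w-\tilde v\le2\sigma .
\]
Finally set
\[
w^\sharp=\tilde v+F(\tilde w-\tilde v),\qquad F(s)=\int_0^se^{-1/s'}\,ds' .
\]
The space--time gradient of $w^\sharp$ is a convex combination of those of $\tilde v$ and $\tilde w$. The weight of the latter is $F'(\tilde w-\tilde v)\ge e^{-2/\sigma}$. Hence
\[
\mathcal Hw^\sharp\le-\frac\sigma4e^{-2/\sigma}\qquad\text{a.e.}
\]
The construction commutes with time shifts and with adding a constant to $v$, and $w^\sharp-v$ is bounded. So $w^\sharp$ is a critical subsolution, strict off the graph of $\gamma_*$.

It remains to check smoothness, for fixed $t$. Away from $\gamma_*(t)$ it is clear. The function $r_2(t,\cdot)$ is smooth, and flat at $\gamma_*(t)$. By Theorem \ref{main}(iv), $\tilde v(t,\cdot)$ is therefore smooth near $\gamma_*(t)$ as well. Moreover $|D^j\tilde w|\le C_j\sigma^{-2j}$ for $j\ge1$, and $F$ is flat at $0$. So all derivatives of $F(\tilde w-\tilde v)$ tend to zero as $x\to\gamma_*(t)$, and $w^\sharp(t,\cdot)\in C^\infty(\T^N)$.
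\end{proof}

\section{Genericity and critical values}\label{sec7}

The proof of the next theorem is a jet argument of the kind used for generic observability \cite{Ae}.

\begin{theorem}\label{generic}
There is a finite dimensional space $\mathcal V$ of trigonometric polynomials, depending only on $N$, with the following property. Let $m\ge2$, and let $H_1,\dots,H_m$ satisfy (H1)--(H3). Then, for Lebesgue almost every $(V_1,V_2)\in\mathcal V^2$, the Hamiltonians
\[
H_1+V_1,\quad H_2+V_2,\quad H_3,\ \dots,\ H_m
\]
satisfy (S) on the whole of $\X$.

In particular, there is an open and dense set of $(V_i)\in C^\infty(\T^N)^m$ such that the conclusions of Theorems \ref{main} and \ref{smooth} hold for $(H_i+V_i)$ and every $A$ satisfying (A1)--(A3).
\end{theorem}

\begin{proof}
Put $n=16N+3$. Choose $\mathcal V$ so that its elements realize arbitrary $(n+1)$--jets at any two distinct points. This is possible by Hermite interpolation, using the standard embedding of $\T^N$ in $\R^{2N}$.

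Fix $V_1$. Let $\phi_t$ be the flow of $H=H_1+V_1$, and let $x_z(t)$ be the projection of $\phi_tz$ on $\T^N$. For $V_2=f$, the derivatives at $t=0$ of
\[
o_z(t)=(H_2-H)(\phi_tz)+f(x_z(t))
\]
are observables evaluated at $z$. They depend affinely on $f$.

Suppose that $z$ is not an equilibrium of $H$. Then $x_z(t)-x_z(0)$ vanishes to order exactly $e\in\{1,2\}$. Indeed, if $D_pH(z)=0$, then $\ddot x_z(0)=-D_p^2H(z)D_xH(z)\ne0$. We test with functions $f$ which, in a chart centered at $x_z(0)$, have the jets of
\[
g^q,\qquad g\text{ a linear form},\quad q=1,3,\dots,8N+1 .
\]

Let first $z'\ne z$. If $x_{z'}(0)\ne x_z(0)$, we prescribe the zero jet at $x_{z'}(0)$. For a suitable $g$, the function $f(x_z(t))-f(x_{z'}(t))$ then vanishes to order exactly $eq$. If $x_{z'}(0)=x_z(0)$, the initial velocities differ, and we choose $g$ separating them. Since $q$ is odd, the order is then exactly $q$. In both cases we get $4N+1$ distinct orders, all at most $n$. So the $n$--jet of $o_z-o_{z'}$ has rank at least $4N+1$ as a function of $f$. The triples $(z,z',f)$ for which this jet vanishes are thus locally contained in submanifolds of codimension $4N+1$. As $(z,z')$ has $4N$ coordinates, their projection on $\mathcal V$ is negligible.

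Let next $\zeta\ne0$ be a tangent vector at $z$, and let $J(t)$ be the corresponding variation of $x_z(t)$. By (H1), it vanishes to order exactly $e'\in\{0,1\}$. For a suitable $g$, the function $Df(x_z(t))\cdot J(t)$ vanishes to order exactly $e(q-1)+e'$. The same dimension count applies to the triples $(z,\zeta,f)$.

We exchange the roles of the two Hamiltonians and apply Fubini's theorem. For a.e.\ $(V_1,V_2)$, we find that the observables separate $z$ from all other points, and their differentials span at $z$, unless $z$ is a common equilibrium of $H_1+V_1$ and $H_2+V_2$. A common equilibrium lies on the $N$--dimensional manifold $\{D_pH_1=0\}$ and imposes $2N$ independent conditions on $(V_1,V_2)$. So there is none for a.e.\ $(V_1,V_2)$. This proves the first assertion, and hence density.

Finally, $K$ can be chosen locally constant in $(V_i)$. Condition (S) on $K$ involves only finitely many observables, so it is open.
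\end{proof}

For $P\in\R^N$, let $\overline H(P)$ be the pathwise critical value of the Hamiltonians $H_i(x,p+P)$. This is the effective Hamiltonian of \eqref{HJ}.

\begin{corollary}\label{C1}
If (S) holds on $\X$, then Theorems \ref{main} and \ref{smooth} apply to $H_i(x,p+P)$ for every $P$, and $\overline H\in C^1(\R^N)$.
\end{corollary}

\begin{proof}
Translations in $p$ are symplectic, so they preserve (S). Let $\gamma^P_*$ be the global minimizer for the Lagrangians $L_i-P\cdot q$, and put $\rho(P)=\EE\int_0^1\dot\gamma_*^P\,dt$. Using $\gamma_*^P$ as a competitor for another class $P'$, we get
\[
\overline H(P')\ge\overline H(P)+\rho(P)\cdot(P'-P).
\]
If $P_k\to P$, then a.s.\ $\gamma_*^{P_k}\to\gamma_*^P$ locally uniformly, by compactness and uniqueness. So $\rho$ is a continuous selection of subgradients of $\overline H$, which is therefore $C^1$.
\end{proof}

We close by returning to the weakly coupled system
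\begin{equation}\label{system}
H_i(x,-Du_i)+\sum_ja_{ij}u_j=\alpha,\qquad i=1,\dots,m .
\end{equation}
The minus sign only compensates for the fact that curves are run backward in \cite{MSTY,ISZ,DSZ}. Let $\beta$ be the critical value of \eqref{system}, that is, the unique $\alpha$ for which it has a viscosity solution. Applied to such a solution, the random Lax--Oleinik formula of \cite{DSZ} gives
\begin{equation}\label{adapted}
\inf_\gamma\EE\,\Ac_{0,n}(\gamma)=-\beta n+O(1).
\end{equation}
The infimum is over nonanticipating random curves issuing from a fixed point.

\begin{theorem}\label{gap}
If (S) holds on $K$, then $\beta<\beta_*$. Hence every point of $\T^N$ is the base of anticipating random cycles with arbitrarily negative expected $(L+\beta)$--action.
\end{theorem}

\begin{proof}
The second assertion follows from the first, since $\EE h_{0,n}(y,y)=-\beta_*n+o(n)$. By \eqref{adapted}, $\beta\le\beta_*$. Suppose that equality holds.

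The defect in \eqref{dom}, for the entire solution $u$, is nonnegative and additive over time intervals. By \eqref{adapted}, there are nonanticipating curves on $[0,n]$ with expected defect $o(n)$. Selecting subintervals and shifting them, we obtain nonanticipating curves on intervals $[-R_k,R_k]$, with $R_k\to\infty$, whose total defect tends to zero in mean. Along a subsequence it does so a.s. By Proposition \ref{basic}(c) and Theorem \ref{main}(i), these curves converge a.s.\ to $\gamma_*$. So $z_0=z_*(0)$ depends only on $\omega|_{(-\infty,0]}$.

Fix a typical past. The orbit of $z_0$ is minimizing on $[0,\infty)$ for almost every future. By (A3) and continuity in the switching times, it is minimizing for every future. Let $z$ be any image of $z_0$ under a finite composition of the flows $\phi^j_t$, $t\ge0$. For each $i$, the forward $H_i$--orbit of $z$ then minimizes the action of $L_i$. Its empirical measures accumulate at Mather measures of $L_i$, whose energy is the critical value of $H_i$ \cite{Ca}. So $H_i(z)$ does not depend on the choice of $z$.

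It follows that every observable is constant on the set of these points $z$, which lie in $K$. By (S) they all coincide, so $z_0$ is an equilibrium of every $H_i$. But then the differentials of all observables vanish at $z_0$, contradicting (S).
\end{proof}

\appendix

\section{Minimizers}\label{appA}

We prove Proposition \ref{basic}, relying on the autonomous theory in \cite{Fa}. A compact interval contains finitely many switching times. So (c), the existence of minimizers, and the Euler--Lagrange equation on each holding interval follow from that theory. Varying the position at a switching time shows that $p$ is continuous.

On a unit interval, a minimizer has action at most $C$, by comparison with a segment. Since the $L_i$ are bounded below, $\int|L_\omega|\le C$ there, and (H3) gives $\int|\dot p|\le C$. At some time of the interval $L_\omega\le C$, and so $|p|\le C$. This proves (a).

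For (b), compare $\gamma$ with
\[
r\mapsto\gamma(r)+(1-(r-s))^+\xi+(1-(t-r))^+\eta .
\]
The first variation is $p(t)\cdot\eta-p(s)\cdot\xi$. The remainder is uniformly quadratic for bounded $\xi,\eta$, by (a). The Lipschitz bound follows, and it settles the case of large $\xi,\eta$.

For (d), the function $T_{s,t}\varphi$ is $C$--Lipschitz when $t-s\ge1$, by (b). If $t-s<1$, an optimal curve has $|p(s)|\le\operatorname{Lip}\varphi$, and its action is bounded by comparison with a constant curve. By (H3), $p(t)$ is bounded. Since $p(t)$ is a superdifferential of $T_{s,t}\varphi$, this gives the Lipschitz bound in $x$. On each holding interval $T_{s,t}\varphi$ is the usual Lax--Oleinik solution. So the equation holds a.e., and it bounds the time derivative.

\section{Invariant manifolds}\label{appB}

We use the following results, see \cite[Sections 3 and 5]{Ru}. Let $\theta$ be invertible and ergodic. Let $F_\omega$ be a measurable family of $C^\infty$ embeddings of a fixed ball of $\R^k$ into $\R^k$, with $F_\omega(0)=0$. Assume that the derivatives of each order, and $DF_\omega(0)^{-1}$, are bounded uniformly in $\omega$. Write $F^n_\omega$ for the compositions along the orbit of $\omega$.

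\emph{Oseledets' theorem.} Almost surely $\R^k$ splits into equivariant subspaces, on whose nonzero vectors $\frac1n\log|DF^n_\omega(0)\zeta|$ has the same deterministic limit as $n\to+\infty$ and as $n\to-\infty$. These limits are the Lyapunov exponents.

\emph{Stable manifold theorem.} Suppose that no exponent lies in $[-\mu,\mu]$, where $\mu>0$. Then a.s.\ there are $b>a>0$ such that
\[
\{z\mid|z|<a,\ |F^n_\omega(z)|\le be^{-\mu n}\text{ for all }n\ge0\}
\]
is a $C^\infty$ submanifold of the ball $\{|z|<a\}$. It is tangent at $0$ to the sum of the subspaces with negative exponent.

We apply these results to the time one maps of the switched flow, read in charts centered on $z_*$, and to their inverses. The uniform bounds hold because $z_*$ stays in $K$. At noninteger times the manifolds are transported by the flow.

\end{document}
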